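# Thermalization in the isolated Sachdev–Ye–Kitaev model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isolated Sachdev–Ye–Kitaev model thermalizes for every sufficiently large, fixed interaction order $q$. The system starts in a product state, is driven out of equilibrium by a one-body force of arbitrary strength, and is then left to its own unitary dynamics. Its large $N$ Green function converges exponentially fast to the KMS solution of the Schwinger–Dyson equation, at the temperature determined by the energy. The drive may last for a time of order $q$, and the lower bound on $q$ depends only on how close the energy is allowed to come to the ends of the spectrum. We derive the Kadanoff–Baym equation from the finite system and control its memory term by means of an exact Riccati equation.

## 1 Introduction

A large interacting quantum system that has been disturbed and then left alone is expected to forget everything about the disturbance except the energy it received. Its correlation functions should become those of thermal equilibrium. The Sachdev–Ye–Kitaev (SYK) model [SY, K, MS], in which $N$ Majorana fermions interact in groups of $q$, is a standard test of this expectation in the absence of quasiparticles. Eberlein, Kasper, Sachdev and Steinberg [EKSS] integrated its Kadanoff–Baym equation numerically after a quench and observed exponential approach to a thermal Green function; see also [BJS, OL].

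To see why this is hard to prove, compare it with a small system coupled to a free thermal field. There the reservoir is in a KMS state from the outset, and it imposes its temperature [JP, BFS]. In an isolated system the reservoir seen by one fermion consists of all the others. It is as far from equilibrium as that fermion is, and neither its temperature nor the decay of its correlations is given. The Kadanoff–Baym equation accordingly has a nonlinear memory term that extends over the whole past. Nothing obvious prevents a solution from oscillating forever.

We study the following version of the problem. The system is prepared at time $-T$ in a product state, is driven until time $0$, and afterwards evolves under the SYK Hamiltonian. Let $G^N(t,s)$ be its Green function. We show that

$$
\lim_{s\to\infty}\ \lim_{N\to\infty}G^N(s+\tau,s)=g_\epsilon(\tau)\,\mathbf 1, \tag{1.1}
$$

where $g_\epsilon$ is the thermal solution with the energy density $\epsilon$ left by the drive. The order $q$ is fixed. We need it to be large, and we need $T\le cq$. Any given nonzero temperature is allowed once $q$ is large enough. The case $q=4$ is not covered.

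The closest earlier results concern the leading term of the formal expansion in $1/q$. That term is thermal immediately after a quench, as was found in [EKSS] and extended by Louw and Kehrein [LK] and by Louw [L]. This is a statement about the limit $q\to\infty$ at fixed times, and it does not control the limit $s\to\infty$ for any $q$. Indeed, [EKSS] leaves open whether the leading term describes only a prethermal state, whose corrections relax on another time scale. For our initial states we prove that the whole diagonal Green function relaxes, at a rate bounded below uniformly in $q$.

On the mathematical side, the equilibrium free energy of the model was obtained at high temperature in [GPSZ] and at all temperatures by He [He]. We know of no previous proof of (1.1) for a driven system at finite $q\ge4$. Rigorous thermalization results for other isolated systems include [ST], for a dilute free gas at infinite temperature, and [PC], for typical states at high temperature under a non-resonance assumption.

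Section 2 defines the model, states the theorem and shows that all the energies it admits can be reached. Section 3 reduces the theorem to a bound on the memory term, which is proved in Section 4. The derivation of the Kadanoff–Baym equation is independent of the rest and is given in Section 5.

## 2 The model and the result

### 2.1 The isolated system

Let $q\ge4$ and $d\ge2$ be even, and let $N=nd$. The Majorana operators satisfy $\chi_i^*=\chi_i$ and $\chi_i\chi_{i'}+\chi_{i'}\chi_i=2\delta_{ii'}$. We group them into $n$ blocks and write $i=(k,j)$, with $1\le k\le n$ and $1\le j\le d$. If $\chi_I$ is the ordered product over a set $I$ of indices, the Hamiltonian is

$$
H=\mathrm i^{q/2}\sum_{|I|=q}J_I\chi_I,\qquad 
\mathbb E J_I^2=\sigma_N^2:=\Big[2q\binom{N-1}{q-1}\Big]^{-1}. \tag{2.1}
$$

The $J_I$ are independent centred Gaussian variables. In the notation of [MS], our unit of energy is $\mathcal J=1$.

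### 2.2 The driven system

At time $-T\le0$ every block is in the same even state $\rho$, pure or mixed. We write $\langle\cdot\rangle$ for the product state.

A *drive* is a Borel map $O$ from $[-T,\infty)$ to the orthogonal $d\times d$ matrices, with $O(t)=\mathbf 1$ for $t\ge0$. Neither $\rho$ nor $O$ depends on $N$ or on the couplings. Put $\chi^t_{kj}=\sum_lO_{jl}(t)\chi_{kl}$, and let $H^t$ be (2.1) with $\chi^t$ in place of $\chi$. The dynamics is

$$
\mathrm i\dot V(t)=H^tV(t),\qquad V(-T)=\mathbf 1,\qquad \chi_{kj}(t)=V(t)^*\chi^t_{kj}V(t).
$$

Adding to $H$, for $t<0$, an arbitrary time-dependent quadratic term that acts identically on each block gives a dynamics of this form in the interaction picture. Jumps of $O$ describe sudden quenches. The quantities we study are

$$
G^N_{jl}(t,s)=\frac1n\sum_{k=1}^n\langle\chi_{kj}(t)\chi_{kl}(s)\rangle,\qquad 
\epsilon_N=\frac{2q^2}{N}\,\mathbb E\langle V(0)^*HV(0)\rangle . \tag{2.2}
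$$

### 2.3 The dynamics at large $N$

Inner products are antilinear in the first argument, and real parts of matrices are taken entrywise. The proof of the next statement is postponed to Section 5.

**Proposition 2.1.** *For all $t,s\ge-T$, the matrix $G^N(t,s)$ converges in mean square to a deterministic matrix $G(t,s)$. The kernel $g=d^{-1}\operatorname{Tr}G$ has the form $g(t,s)=\langle\psi_t,\psi_s\rangle$, for a Borel family of unit vectors in a separable Hilbert space. Put $h=g^{q-1}$. For each $s\ge-T$, the function $G(\cdot,s)$ is $C^1$ on $[0,\infty)$ and satisfies there*

$$
q\,\partial_tG(t,s)=-2\int_{-T}^t\operatorname{Re}h(t,u)\,G(u,s)\,du+2\int_{-T}^sh(t,u)\operatorname{Re}G(u,s)\,du. \tag{2.3}
$$

*Moreover $\epsilon_N\to\epsilon$, where*

$$
\epsilon=2\operatorname{Im}\int_{-T}^tg(t,u)^q\,du\qquad\text{for all }t\ge0. \tag{2.4}
$$

With $a=\operatorname{Re}g$, the trace of (2.3) is the Kadanoff–Baym equation

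$$
q\,\partial_tg(t,s)=-2\int_{-T}^t\operatorname{Re}h(t,u)\,g(u,s)\,du+2\int_{-T}^sh(t,u)\,a(u,s)\,du,\qquad t\ge0 . \tag{2.5}
$$

By a *solution* we mean any kernel $g(t,s)=\langle\psi_t,\psi_s\rangle$ as in the proposition that satisfies (2.5). Our estimates on $g$ use nothing else about the drive.

We write $\hat f(\omega)=\int\mathrm e^{\mathrm i\omega\tau}f(\tau)\,d\tau$. A *thermal solution* at inverse temperature $\beta\in\mathbb R$ is a continuous, integrable, positive definite function $f$ with $f(0)=1$, such that $f(t-s)$ solves (2.5) with $T=\infty$ and satisfies the KMS condition

$$
\hat f(-\omega)=\mathrm e^{-\beta\omega}\hat f(\omega). \tag{2.6}
$$

### 2.4 The result

We shall see that $|\epsilon|\le2$ always holds. We write $\epsilon=2\sin\alpha$ and $v=\cos\alpha$, with $|\alpha|\le\pi/2$.

**Theorem 2.2.** *Let $0<\theta\le1$. There are $q_0,c,C>0$, depending only on $\theta$, with the following property. Let $q\ge q_0$ be even. Consider any $d$, any $\rho$ and any drive of duration $T\le cq$ for which*

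$$
\epsilon^2\le4(1-\theta^2),\qquad\text{that is,}\quad v\ge\theta. \tag{2.7}
$$

*Put $t_1=C(T+1)$. Then there is a thermal solution $g_\epsilon$, depending only on $q$ and $\epsilon$, such that*

$$
|g(s+\tau,s)-g_\epsilon(\tau)|\le\frac Cq\,\mathrm e^{-\theta(s-t_1-\tau)/8},\qquad s\ge t_1,\ \tau\ge0, \tag{2.8}
$$

$$
|G_{jl}(t,s)-\delta_{jl}\,g(t,s)|\le C\,\mathrm e^{-\theta(t-t_1)/q},\qquad t\ge t_1,\ s\ge0. \tag{2.9}
$$

*Its inverse temperature $\beta$ is the one at which the Gibbs state has the same energy:*

$$
\lim_{N\to\infty}\frac{2q^2}{N}\,\mathbb E\,\frac{\operatorname{Tr}H\mathrm e^{-\beta H}}{\operatorname{Tr}\mathrm e^{-\beta H}}=\epsilon . \tag{2.10}
$$

*Finally, $\beta=-2\alpha/\cos\alpha+o(1)$ as $q\to\infty$, uniformly under (2.7).*

Estimates (2.8) and (2.9) together give (1.1).

*Remarks.* 1) There are two time scales. At a fixed lag $\tau$, the function $g$ relaxes at a rate of order at least one. The polarization of the blocks, which is measured by the left side of (2.9), decays at a rate of order $1/q$.

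2) Without a drive one has $\epsilon=\beta=0$. In that case Kourkoulou and Maldacena [KM] observed that symmetry makes $g$ thermal from the start. The drive destroys this symmetry and produces a finite temperature.

3) The cases of small $q$, of zero temperature and of drives much longer than $q$ remain open. For all drives and all energies we do obtain a rigorous version of the leading order result of [EKSS, LK]; see Lemma 3.2.

### 2.5 The energy condition

A single quench suffices to produce every energy admitted by (2.7). The theorem therefore covers arbitrarily low temperatures of either sign.

**Proposition 2.3.** *Fix $T$ with $\tanh T>\sqrt{1-\theta^2}$. For all large even $q$, every $\epsilon$ satisfying (2.7) is produced from a pure state with $d=2$ by a drive that is constant on $[-T,0)$.*

*Proof.* Let $\rho$ be the state with $\langle\mathrm i\chi_{k1}\chi_{k2}\rangle=1$. For $t<0$ let $O(t)=O$ be the rotation with $O_{11}=\cos(\phi/q)$ and $O_{12}=\sin(\phi/q)$, where $|\phi|\le\pi/2$.

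Let $G^0$ and $g^0$ belong to the undriven system started at time $-T$. Since $\rho$ is rotation invariant, $G(0,u)=O^{\mathsf T}G^0(0,u)$ for $u<0$. Thus

$$
g(0,u)=\cos(\phi/q)\,g^0(0,u)+\tfrac12\sin(\phi/q)\,(G^0_{12}-G^0_{21})(0,u).
$$

By (2.3), $G^0$ changes by $O(1/q)$ in bounded times, so $G^0_{12}-G^0_{21}=-2\mathrm i+O(1/q)$. The undriven system has zero energy by (2.4), and Lemma 3.2 below gives $q(g^0(0,u)-1)\to-2\log\cosh u$. Hence $g(0,u)^q\to\mathrm e^{-\mathrm i\phi}\cosh^{-2}u$, and

$$
\epsilon\to-2\sin\phi\,\tanh T
$$

uniformly in $\phi$. Since $\epsilon$ is continuous in $\phi$, the claim follows. ∎

## 3 Proof of Theorem 2.2

### 3.1 Strategy

Equation (2.5) describes one fermion coupled to a quasi-free reservoir with two-point function $2h/q$. If $h$ decays, the Fermi golden rule predicts damping at the rate $2q^{-1}\int^t\operatorname{Re}h(t,u)\,du$. If $g$ is damped at a rate of order $1/q$, then $h=g^{q-1}$ decays at a rate of order one. The task is to enter this circle of implications from an uncontrolled past. We proceed in three steps.

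(a) An exact Riccati equation bounds the influence of the past, whatever it was. This determines $g$ approximately at bounded lags, and shows that these lags contribute about $2v/q$ to the golden rule rate (Section 3.2).

(b) A continuity argument, which uses the positive definiteness of $g$, shows that $h$ decays at all lags (Section 4).

(c) Two solutions with decaying memory and equal energy approach each other. This gives a stationary limit, which satisfies the KMS condition by Boltzmann's argument (Sections 3.3 and 3.4).

Put $\Phi_t=\int_{-T}^th(t,u)\psi_u\,du$. Rearranging (2.5) gives

$$
q\,\partial_tg(t,s)=2\mathrm i\operatorname{Im}\langle\psi_s,\Phi_t\rangle-2\int_s^th(t,u)\,a(u,s)\,du . \tag{3.1}
$$

The real part of this equation is

$$
q\,\partial_ta(t,s)=-2\int_s^t\operatorname{Re}h(t,u)\,a(u,s)\,du,\qquad a(s,s)=1. \tag{3.2}
$$

So $a$ is the fundamental solution of a linear Volterra equation. Explicitly, if $r\ge0$ and $q\dot y(t)=-2\int_r^t\operatorname{Re}h(t,u)\,y(u)\,du+f(t)$ for $t\ge r$, then

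$$
y(t)=a(t,r)\,y(r)+\frac1q\int_r^ta(t,w)f(w)\,dw. \tag{3.3}
$$

### 3.2 A Riccati equation

**Lemma 3.1.** *For any solution, $Z(t)=\langle\psi_t,\Phi_t\rangle=\int_{-T}^tg(t,u)^q\,du$ satisfies*

$$
\dot Z(t)=1-\|\Phi_t\|^2,\qquad t\ge0. \tag{3.4}
$$

*Consequently $\epsilon=2\operatorname{Im}Z$ is constant, $|\epsilon|\le2$, and*

$$
\int_s^t\|\Phi_w\|\,dw\le t-s+2,\qquad 1\le s\le t. \tag{3.5}
$$

*If $T=0$, then (3.5) holds for $0\le s\le t$.*

*Proof.* We have $\dot Z=1+\int_{-T}^th(t,u)\,q\partial_tg(t,u)\,du$. Inserting (2.5), with $u$ and $w$ ranging over $[-T,t]$, we obtain

$$
\dot Z=1-\iint h(t,u)\big(h+\bar h\big)(t,w)\,g(w,u)\,dw\,du+2\iint_{w<u}h(t,u)h(t,w)\,a(w,u)\,dw\,du .
$$

The kernel $a$ is the symmetric part of $g$. The last term therefore equals $\iint h(t,u)h(t,w)g(w,u)\,dw\,du$. After cancellation, what remains is (3.4).

Let $x=\operatorname{Re}Z$. Since $\|\Phi_t\|\ge|Z(t)|$,

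$$
\dot x\le1-\epsilon^2/4-x^2 .
$$

If $|\epsilon|>2$, or if $x<-1$ at some time, then $x$ reaches $-\infty$ in finite time. This is impossible because $|Z(t)|\le t+T$. Comparison also gives $x(t)\le\coth t$. So $-1\le x\le2$ for $t\ge1$. When $T=0$ we have $x(0)=0$, and these bounds hold for all $t\ge0$.

Integrating (3.4) now yields $\int_s^t\|\Phi_w\|^2dw\le t-s+3$. The Cauchy–Schwarz inequality gives (3.5). ∎

The bound $|\epsilon|\le2$ agrees with the bound on $\|H\|$ proved by other means in [BKM].

Next we recall the large $q$ solution of [MS],

$$
U_\epsilon(\tau)=-2\log\Big(\cosh v\tau-\frac{\mathrm i\epsilon}{2}\,\frac{\sinh v\tau}{v}\Big),
$$

defined by continuity at $v=0$. Direct computation shows that $\operatorname{Re}U_\epsilon\le0$ and that, for $\tau\ge0$,

$$
U_\epsilon'(\tau)=\mathrm i\epsilon-2\int_0^\tau\mathrm e^{U_\epsilon},\qquad 
|\mathrm e^{U_\epsilon(\tau)}|\le4\mathrm e^{-2v\tau},\qquad 
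\operatorname{Re}\int_0^\infty\mathrm e^{U_\epsilon}=v. \tag{3.6}
$$

The idea that the energy supplies Cauchy data on the diagonal $t=s$ appears, at leading order, in [LK]. Lemma 3.1 allows us to estimate the error uniformly in the past.

**Lemma 3.2.** *For each $L$ there is $C_L$, depending only on $L$, such that every solution satisfies*

$$
\big|q\big(g(s+\tau,s)-1\big)-U_\epsilon(\tau)\big|+\big|h(s+\tau,s)-\mathrm e^{U_\epsilon(\tau)}\big|\le C_L\,q^{-1/2}
$$

*for $s\ge1$ and $0\le\tau\le L$. If $T=0$, this holds for $s\ge0$.*

*Proof.* Let $U=q(g-1)$ and $\tau=t-s\in[0,L]$. We have $\operatorname{Re}U\le0$. By (3.1) and (3.5), $|U(t,s)|\le2(\tau+2)+\tau^2$. Hence $h=\mathrm e^U+O_L(1/q)$. By (3.2),

$$
\|\psi_t-\psi_s\|^2=2\big(1-a(t,s)\big)\le2\tau^2/q .
$$

Replacing $\psi_s$ by $\psi_t$ in (3.1) therefore gives

$$
\partial_tU(t,s)=\mathrm i\epsilon-2\int_s^t\mathrm e^{U(t,u)}du+O_L\big(q^{-1/2}(1+\|\Phi_t\|)\big).
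$$

Let $m(\tau)=\sup_s|U(s+\tau,s)-U_\epsilon(\tau)|$, with $s$ in the stated range. Subtract the first equation in (3.6), integrate, and use (3.5). Since the exponential is $1$-Lipschitz on the left half plane, we get $m(\tau)\le2L\int_0^\tau m+O_L(q^{-1/2})$. Gronwall's inequality completes the proof. ∎

From here to the end of Section 4 we assume (2.7). Constants depend only on $\theta$, and $q$ is large in terms of $\theta$. We set

$$
A=2\mathrm e^3,\qquad\gamma=3\theta/2,\qquad\kappa=\theta/8 .
$$

The main estimate is the following.

**Theorem 3.3.** *There are $q_0,c,C>0$ such that, if $q\ge q_0$ and $T\le cq$, every solution satisfying (2.7) obeys*

$$
|a(t,s)|\le\mathrm e^{(2-\gamma(t-s))/q},\qquad1\le s\le t, \tag{3.7}
$$

$$
|g(t,s)|^{q-2}\le A\,\mathrm e^{-\theta(t-s)},\qquad1\le s\le t, \tag{3.8}
$$

$$
|g(t,u)|^{q-2}\le\mathrm e^{C(T+1)-\theta t},\qquad-T\le u\le1\le t. \tag{3.9}
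$$

We prove this in Section 4. If $t_1$ is a sufficiently large multiple of $T+1$, then (3.8) and (3.9) combine to give

$$
|h(t,u)|\le|g(t,u)|^{q-2}\le A\,\mathrm e^{-4\kappa(t-u)},\qquad t\ge t_1,\ -T\le u\le t. \tag{3.10}
$$

### 3.3 Convergence

**Lemma 3.4.** *Let $g$ and $\tilde g$ be solutions with the same $\epsilon$, and possibly different $T$. Suppose that both satisfy the bound in (3.10) for all $t\ge0$. If $q$ is large, then*

$$
|g-\tilde g|(s+\tau,s)\le Cq^{-1}\mathrm e^{\kappa(\tau-s)},\qquad s,\tau\ge0 .
$$

*Proof.* Let $0\le s\le t$. Subtracting (2.4) from (3.1) gives

$$
q\,\partial_tg(t,s)=\mathrm i\epsilon-2\int_s^th(t,u)\,a(u,s)\,du+2\mathrm i\operatorname{Im}\int_{-T}^th(t,u)\big[g(s,u)-g(t,u)\big]du. \tag{3.11}
$$

By (3.1) and (3.10), $|\partial_wg(w,u)|\le C/q$ for $w\ge0$ and all $u$. So the square bracket is bounded by $C(t-s)/q$. The same statements hold for $\tilde g$.

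Put $\Delta=q|g-\tilde g|$ on $[0,\infty)^2$. The mean value inequality gives

$$
|h-\tilde h|(t,u)\le A\,\mathrm e^{-4\kappa(t-u)}\Delta(t,u),\qquad0\le u\le t .
$$

Fix a finite $t^*$, restrict all times to be at most $t^*$, and define

$$
Y(\tau)=\sup_{s\ge0}\mathrm e^{\kappa(s-\tau)}\Delta(s+\tau,s),\qquad S=\sup_\tau Y(\tau)<\infty .
$$

For $0\le u\le t$ we then have

$$
\Delta(t,u)\le S\,\mathrm e^{-\kappa t}\mathrm e^{2\kappa(t-u)},\qquad 
\Delta(s,u)\le S\,\mathrm e^{\kappa(t-2s)}\mathrm e^{2\kappa(t-u)} .
$$

Subtract the equations (3.11) for $g$ and $\tilde g$. The energies cancel. The region $u<0$ contributes at most $C\mathrm e^{-4\kappa t}$. Every other term carries a factor $1/q$, except for the variation of $h$ in the first integral. Thus

$$
|q\,\partial_t(g-\tilde g)(t,s)|\le2A\int_s^t\mathrm e^{-4\kappa(t-u)}\Delta(t,u)\,du+\frac{CS}q\,\mathrm e^{\kappa(t-2s)}+C\mathrm e^{-4\kappa t}.
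$$

In the integral $u\ge s$, so $\Delta(t,u)\le\mathrm e^{-\kappa s}\mathrm e^{\kappa(t-u)}Y(t-u)$. We integrate over $t\in[s,s+\tau]$ and use $\Delta(s,s)=0$ and $\tau\mathrm e^{-\kappa\tau}\le C$. The result is

$$
Y(\tau)\le C\int_0^\tau\mathrm e^{-3\kappa r}Y(r)\,dr+C(1+S/q).
$$

Gronwall's inequality gives $S\le C'(1+S/q)$. So $S\le2C'$ for $q\ge2C'$, independently of $t^*$. ∎

*Proof of (2.8).* For $r\ge t_1$, the translate $g(\cdot+r,\cdot+r)$ satisfies the hypotheses of Lemma 3.4. Comparing it with the translate by $t_1$ shows that $g(s+\tau,s)$ is Cauchy as $s\to\infty$, and that its limit $g_\epsilon(\tau)$ obeys (2.8). The same lemma shows that the limit depends only on $q$ and $\epsilon$.

Extend the limit by $g_\epsilon(-\tau)=\overline{g_\epsilon(\tau)}$. It is continuous and positive definite, and it decays exponentially by (3.8). By (3.10) and dominated convergence it satisfies (2.4) and (2.5) with $T=\infty$. ∎

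*Proof of (2.9).* Each entry $K$ of $G-g\mathbf 1$ satisfies the linear equation (2.3), and $|K|\le2$. The anticommutation relations give $\operatorname{Re}K(s,s)=0$. The function $\operatorname{Re}K(\cdot,s)$ solves the Volterra equation in (3.2), so it vanishes for $t\ge s\ge0$. Since $\operatorname{Re}G_{jl}(t,s)=\operatorname{Re}G_{lj}(s,t)$, it vanishes for all $t,s\ge0$.

For $t\ge t_1$ and $s\ge0$, the function $y=K(\cdot,s)$ is therefore given by (3.3) with $r=t_1$ and

$$
|f(t)|\le8\int_{-T}^{t_1}|h(t,u)|\,du\le C\mathrm e^{-4\kappa(t-t_1)} .
$$

Now (2.9) follows from (3.7). ∎

### 3.4 Identification of the limit

In this subsection $g$, $a$ and $h$ denote the limiting functions of one variable.

**Lemma 3.5.** *The function $g$ satisfies (2.6) for some $\beta\in\mathbb R$.*

*Proof.* Let $a_+$ and $h_+$ be the Fourier transforms of the restrictions of $a$ and $\operatorname{Re}h$ to $[0,\infty)$. Equations (3.2) and (2.5) become

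$$
(-\mathrm iq\omega+2h_+)\,a_+=q,\qquad(-\mathrm iq\omega+2h_+)\,\hat g=2\hat h\,\overline{a_+}.
$$

Hence $a_+$ has no real zeros, and

$$
\hat g=\tfrac2q|a_+|^2\,\hat h. \tag{3.12}
$$

The function $\hat g$ is nonnegative, real analytic and not identically zero, so it is positive almost everywhere. Since $\hat h$ is a multiple of a convolution power of $\hat g$, it is positive everywhere. By (3.12), so is $\hat g$. As $|a_+|$ is even,

$$
\ell(\omega):=\log\frac{\hat g(\omega)}{\hat g(-\omega)}=\log\frac{\hat h(\omega)}{\hat h(-\omega)} .
$$

On the hyperplane $\omega_1+\dots+\omega_q=0$ put $\Pi_\pm=\prod_j\hat g(\pm\omega_j)$. Integrating out all variables except $\omega_1=\omega$ turns $\Pi_\pm$ into a fixed multiple of $\hat g(\pm\omega)\hat h(\mp\omega)$. These two functions are equal. They are integrable against $|\ell|$, because $|\ell|\mathrm e^{-|\ell|}\le1$ gives

$$
\hat g(\omega)\hat h(-\omega)|\ell(\omega)|\le\hat g(\omega)\hat h(\omega)+\hat g(-\omega)\hat h(-\omega).
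$$

By symmetry in the $\omega_j$,

$$
\int(\Pi_+-\Pi_-)\log\frac{\Pi_+}{\Pi_-}=q\int(\Pi_+-\Pi_-)\,\ell(\omega_1)=0 .
$$

The integrand on the left is continuous and nonnegative, so $\sum_j\ell(\omega_j)=0$ on the hyperplane. Since $\ell$ is odd and $q\ge4$, it is additive. Being continuous, it equals $\beta\omega$ for some $\beta$. ∎

The function $g^q$ satisfies (2.6) with the same $\beta$. By Lemma 3.2 and (3.8), $g^q-\mathrm e^{U_\epsilon}\to0$ in $L^1$ as $q\to\infty$, uniformly under (2.7). The Fourier transform of $\mathrm e^{U_\epsilon(\tau)}=v^2\cosh^{-2}(v\tau-\mathrm i\alpha)$ is

$$
\mathrm e^{-\alpha\omega/v}\,\frac{\pi\omega}{\sinh(\pi\omega/2v)} .
$$

Comparing the values at $\omega=\pm1$ gives $\beta=-2\alpha/v+o(1)$.

Only (2.10) is left, and here we use He's results [He, Theorem 1.1(i) and Lemma 2.4]. For $\beta>0$ and $\nu\in(2\mathbb Z+1)\pi/\beta$, write $F^\sim(\nu)=\int_0^\beta\mathrm e^{\mathrm i\nu x}F(x)\,dx$. In our normalization these results read as follows.

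*There is exactly one function of the form $F(x)=\int\frac{\cosh\omega(\beta/2-x)}{\cosh(\beta\omega/2)}\,\mu(d\omega)$, with $\mu$ a probability measure on $[0,\infty)$, that solves the Schwinger–Dyson equation*

$$
2/F^\sim(\nu)=-\mathrm i\nu-q^{-1}(F^{q-1})^\sim(\nu). \tag{3.13}
$$

*Moreover, $N^{-1}\mathbb E\log\operatorname{Tr}\mathrm e^{-\beta H}$ converges to a $C^1$ function of $\beta$ with derivative $(2q^2)^{-1}\int_0^\beta F^q$.*

By convexity, the left side of (2.10) equals $-\int_0^\beta F^q$.

Suppose our $\beta$ is positive. By (2.6), $g$ extends analytically to the strip $-\beta<\operatorname{Im}\tau<0$, with $g(\tau-\mathrm i\beta)=\overline{g(\tau)}$. The function $F(x)=g(-\mathrm ix)$ has the required form. For $\nu>0$, the Fourier representation and (2.6) give

$$
F^\sim(\nu)=2\mathrm i\int_0^\infty\mathrm e^{-\nu r}a(r)\,dr,\qquad(F^{q-1})^\sim(\nu)=2\mathrm i\int_0^\infty\mathrm e^{-\nu r}\operatorname{Re}h(r)\,dr .
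$$

So (3.13) is the Laplace transform of (3.2), and negative $\nu$ follow by conjugation. Cauchy's theorem on the right half of the strip gives

$$
\epsilon=2\operatorname{Im}\int_0^\infty g^q=-\int_0^\beta F^q,
$$

which is (2.10).

For $\beta<0$, apply this to $\bar g$ and use that $H$ and $-H$ have the same law. For $\beta=0$ the function $g$ is real and both sides vanish. This proves Theorem 2.2, given Theorem 3.3 and Proposition 2.1. ∎

## 4 Decay of the memory

We prove Theorem 3.3 by a continuity argument. We may assume $T+1\le2cq\le q$.

Suppose that (3.8) holds for $1\le s\le t\le t^*$, with $t^*$ finite. This is so for $t^*$ close to $1$, since $|g|\le1$. We shall prove (3.7) and (3.9) up to time $t^*$, and then (3.8) with $A/2$ in place of $A$. No constant will depend on $t^*$. Since $g$ is continuous on $[1,\infty)^2$, the theorem follows. All times below are at most $t^*$.

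### 4.1 The golden rule

Choose $L$ so that $(2A+4)\mathrm e^{-\theta L}/\theta\le\theta/8$. Use Lemma 3.2 and (3.6) for lags up to $L$, and (3.8) for larger lags. For large $q$ this gives

$$
\Gamma(t,s):=2\int_s^t\operatorname{Re}h(t,u)\,du\ge2v-\frac\theta4\ge\frac{7\theta}4,\qquad s\ge1,\ t-s\ge L. \tag{4.1}
$$

For $\tau=t-s\le L$, the same lemma gives

$$
0<a(t,s)\le\exp\big[(\log4+\tfrac12-2\theta\tau)/q\big].
$$

So (3.7) holds with strict inequality at these lags.

Fix $s\ge1$, and suppose that $t>s+L$ is the first time at which equality holds in (3.7). Write $a_0=|a(t,s)|$. For $s\le u\le t$,

$$
|a(u,s)|\le a_0\,\mathrm e^{\gamma(t-u)/q}\le a_0\,\mathrm e^{\theta(t-u)/2}.
$$

By (3.2) and (3.8), $|q\partial_wa(w,s)|\le4A\theta^{-1}a_0\,\mathrm e^{\theta(t-w)/2}$ for $s\le w\le t$. Hence

$$
|a(u,s)-a(t,s)|\le\frac{8A}{\theta^2q}\,a_0\,\mathrm e^{\theta(t-u)/2}.
$$

Inserting this into (3.2), we find

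$$
|q\,\partial_ta(t,s)+\Gamma(t,s)\,a(t,s)|\le\frac{32A^2}{\theta^3q}\,a_0 .
$$

For large $q$, (4.1) now implies $q\partial_t\log|a(t,s)|<-\gamma$. This is impossible at a first time of equality, so (3.7) holds.

### 4.2 The influence of the drive

Define

$$
W(t)=\int_{-T}^1|h(t,u)|\,du,\qquad M(t)=\int_1^t\mathrm e^{\gamma(w-1)/q}\,W(w)\,dw .
$$

The trivial bound $W\le T+1$ is too weak, since it allows the memory of the drive to outweigh the damping. We use instead that the vectors $\psi_t$ move apart, so they cannot all remain close to a fixed $\psi_u$.

Let $m=(q-2)/2$. The vectors $\psi_t^{\otimes m}$, $1\le t\le t^*$, have Gram kernel $g^m$. By (3.8) its modulus is at most $\sqrt A\,\mathrm e^{-\theta|t-s|/2}$. Schur's test bounds the corresponding operator on $L^2([1,t^*])$ by $4\sqrt A/\theta$. Therefore, for every $u$,

$$
\int_1^{t^*}|g(t,u)|^{q-2}dt=\int_1^{t^*}\big|\langle\psi_t^{\otimes m},\psi_u^{\otimes m}\rangle\big|^2dt\le4\sqrt A/\theta .
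$$

Integrating over $u\in[-T,1]$ gives

$$
M(t)\le C_1(T+1)\quad\text{for }t\le q+1,\qquad C_1=4\mathrm e^\gamma\sqrt A/\theta. \tag{4.2}
$$

For $u\in[-T,1]$, equation (2.5) shows that $y=g(\cdot,u)$ is given by (3.3) with $r=1$ and $|f|\le4W$. By (3.7),

$$
|g(t,u)|\le\mathrm e^{(2-\gamma(t-1))/q}\big(1+4M(t)/q\big).
$$

For $q\ge12$ it follows that

$$
|g(t,u)|^{q-2}\le\exp\big(2+4M(t)-\tfrac54\theta(t-1)\big). \tag{4.3}
$$

As long as $M\le C_1(T+1)+1$, this bounds the increase of $M$ after time $q+1$ by

$$
\theta^{-1}(T+1)\exp\big(6+4C_1(T+1)-\theta q\big).
$$

That quantity is less than $1$ if $8C_1c\le\theta/2$ and $q$ is large. By (4.2) and continuity,

$$
M(t)\le C_1(T+1)+1\qquad\text{for all }t\le t^*. \tag{4.4}
$$

Now (3.9) follows from (4.3).

### 4.3 The imaginary part

Let $1\le s\le t$ and $\tau=t-s$. By (2.5), the function $y=g(\cdot,s)$ is given by (3.3) with $r=s$ and the purely imaginary source

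$$
f(w)=2\mathrm i\operatorname{Im}\int_{-T}^sh(w,u)\,g(s,u)\,du .
$$

The two terms in (3.3) are thus the real and imaginary parts of $g$. By (3.7),

$$
|g(t,s)|^2\le\mathrm e^{2(2-\gamma\tau)/q}\Big(1+\frac{B^2}{q^2}\Big),\qquad B=\int_s^t\mathrm e^{\gamma(w-s)/q}|f(w)|\,dw. \tag{4.5}
$$

We estimate $B$ in two ways. First, (3.8) gives $|f(w)|\le2W(w)+2A\theta^{-1}\mathrm e^{-\theta(w-s)}$. So $B\le C(T+1)$ by (4.4).

Second, the integral defining $f$ equals $\langle\psi_s,\Phi_w\rangle-\int_s^wh(w,u)g(s,u)\,du$. Hence $|f(w)|\le2\|\Phi_w\|+2A/\theta$, and (3.5) gives $B\le C(\tau+1)$ for $\tau\le q$. For $\tau>q$ this last bound follows from the first one, because $T+1\le q$.

Multiplying the two bounds,

$$
B^2\le C_2(T+1)(\tau+1)\le2cC_2\,q\,(\tau+1),
$$

where $C_2$ does not depend on $c$. We take $c$ so small that also $cC_2\le\theta/4$. Then (4.5) yields

$$
|g(t,s)|^{q-2}\le\exp\Big(2-\frac54\theta\tau+\frac{B^2}{2q}\Big)\le\mathrm e^3\,\mathrm e^{-\theta\tau}=\frac A2\,\mathrm e^{-\theta\tau}.
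$$

This closes the continuity argument and proves Theorem 3.3. ∎

## 5 Proof of Proposition 2.1

Here $q\ge4$ is any even integer. As in the equilibrium theory [He], we start from Gaussian integration by parts. It leads to a hierarchy of equations, whose uniqueness we prove on successive short time intervals, in the manner familiar from mean field limits [Sp].

**Correlation functions.** The Keldysh contour $\mathcal C_b$ consists of two copies of $[-T,b]$, the first traversed forward and the second backward. The integral over $\mathcal C_b$ is the integral over the first copy minus that over the second. A point $z$ has a real time $t_z$, and we write $O(z)=O(t_z)$. The symbol $\mathcal T$ puts operators at later contour points to the left, with the sign of the permutation. Ties are left in the written order.

A *leg* is a pair $x=(z,f)$, with $f$ a unit vector in $\mathbb R^d$. It defines the unitary operators

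$$
\chi_k(x)=V(t_z)^*\Big(\sum_jf_j\chi_{kj}\Big)V(t_z).
$$

For a list $X=((x_1,y_1),\dots,(x_r,y_r))$ of pairs of legs, put

$$
[X]=\Big\langle\mathcal T\prod_{k=1}^r\chi_k(x_k)\chi_k(y_k)\Big\rangle,\qquad|[X]|\le1 .
$$

For two lists $X,X'$ placed on disjoint sets of blocks, define

$$
F^1_N=\mathbb E[X\cup X'],\qquad F^2_N=\mathbb E\big([X][X']\big),\qquad F^3_N=\mathbb E[X]\;\mathbb E[X'].
$$

By permutation symmetry, these do not depend on which distinct blocks are used.

**The hierarchy.** Let $x=(z,f)$ be a leg on block $k$, with partner $y$. By antisymmetry it suffices to treat the case where $x$ is the first member of its pair. Write $[X]=\langle\mathcal T\chi_k(x)R\rangle$.

Different blocks anticommute at equal times. So, as $z$ moves along its branch, $[X]$ is absolutely continuous in $t_z$ except where $x$ passes $y$. There it jumps by the anticommutator of the two legs, up to sign, times the correlation function with this pair removed.

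To compute the derivative, expand $\sum_jf_j\chi_{kj}=\sum_j(O(z)f)_j\chi^{t_z}_{kj}$. If $\chi_I=\pm\chi_i\chi_{I'}$, then $[\chi_I,\chi_i]=\mp2\chi_{I'}$, while $[\chi_I,\chi_i]=0$ for $i\notin I$. We then use $\mathbb E(J_I\,\cdot)=\sigma_N^2\,\mathbb E\,\partial_{J_I}(\cdot)$. By Duhamel's formula, $\partial_{J_I}$ inserts $-\mathrm i\int_{\mathcal C_b}\mathrm i^{q/2}\chi_I(w)\,dw$ under $\mathcal T$. Here $\chi_m(w)$ denotes $\chi_m(t_w)$ placed at $w$.

The numerical factors multiply to $-2(-1)^{q/2}\sigma_N^2$. Regrouping the new operators into pairs gives another factor $(-1)^{q/2}$. Thus

$$
\frac{d}{dt_z}\mathbb E[X]=-2\sigma_N^2\sum_j(O(z)f)_j\sum_{I'}\int_{\mathcal C_b}dw\;\mathbb E\Big\langle\mathcal T\prod_{m\in I'}\big(\chi_m(z)\chi_m(w)\big)\,\chi_{kj}(w)\,R\Big\rangle, \tag{5.1}
$$

where $I'$ runs over the sets of $q-1$ indices not containing $(k,j)$.

For all but a fraction $O(1/N)$ of these sets, the indices lie in $q-1$ different blocks not used by $X$ or $X'$. Every expectation in (5.1) is bounded by $1$, and $2\sigma_N^2\binom{N-1}{q-1}=1/q$. So the remaining sets contribute $O(1/N)$.

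In $F^2_N$ the derivative $\partial_{J_I}$ can also act on $[X']$. Since $\partial_{J_I}[X']$ is bounded, this contributes at most a constant times

$$
\sigma_N^2\,\mathbb E\sum_{I'}|\langle\mathcal T\chi_{I'}(z)R\rangle| .
$$

Fix $q-2$ elements of $I'$. Because $\|\sum_mc_m\chi_m\|\le2(\sum_m|c_m|^2)^{1/2}$ for complex $c_m$, the sum over the last element is at most $2\sqrt N$. The contribution is therefore $O(N^{-1/2})$.

Now suppose $t_z>t_0$, and let $z_0$ be the point at time $t_0$ on the branch of $z$. Integrating (5.1), we find that each of $F^1_N$, $F^2_N$ and $F^3_N$ satisfies

$$
F_N(X,X')=F_N(X_0,X')+\eta\,F_N(X_1,X')-\frac1q\int_{t_0}^{t_z}dt_{z'}\int_{\mathcal C_b}dw\;\operatorname{Av}F_N(X_{z',w},X')+o(1). \tag{5.2}
$$

The notation is as follows.

- In $X_0$, the leg $x$ is replaced by $(z_0,f)$.
- In $X_1$, the pair $(x,y)$ is removed. The coefficient $\eta$ depends only on the legs and on $t_0$, and $|\eta|\le2$.
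- In $X_{z',w}$, the leg $x$ is replaced by $(w,O(w)^{\mathsf T}O(z')f)$, and $q-1$ pairs $\big((z',O(z')^{\mathsf T}e_j),(w,O(w)^{\mathsf T}e_j)\big)$ are added. Here $e_j$ is a coordinate vector, and $\operatorname{Av}$ averages independently over the label $j$ of each added pair.

The same relation holds for a leg of $X'$.

**Uniqueness.** Choose two of the three sequences, possibly equal, and call them $F$ and $F'$. Put

$$
D(X,X')=\limsup_{N,N'\to\infty}|F_N(X,X')-F'_{N'}(X,X')|\le2 .
$$

If all legs are at time $-T$, then $D=0$, because the initial state is a product of even states.

Suppose that $D=0$ whenever all legs have times at most $t_0$. Take $b=t_0+\delta$. Let $D_p$ be the supremum of $D$ over all lists on $\mathcal C_b$ with at most $p$ legs later than $t_0$. Then $D_0=0$, and (5.2) together with Fatou's lemma gives

$$
D_p\le3D_{p-1}+2q^{-1}\delta\,(b+T)\,D_{p+2q}.
$$

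Hence $D_*=\sup_p6^{-p}D_p$ satisfies

$$
D_*\le\Big(\tfrac12+2\cdot6^{2q}q^{-1}\delta\,(b+T)\Big)D_* .
$$

So $D_*=0$ if $\delta$ is small. One $\delta$ serves for all $b$ in a bounded interval, and therefore $D$ vanishes identically.

**Conclusion.** The three sequences converge to a common limit. Comparing $F^1$ with $F^3$ shows that $\lim\mathbb E[X]$ is the product of the limits for the individual pairs.

A single pair with legs $O(t)^{\mathsf T}e_j$ at time $t$ on the backward branch and $O(s)^{\mathsf T}e_l$ at time $s$ on the forward branch gives $\mathbb EG^N_{jl}(t,s)$. Call the limit $G_{jl}(t,s)$. Comparing $F^2$ with $F^3$ shows that the variance of $G^N_{jl}(t,s)$ tends to zero.

The kernel $O(t)^{\mathsf T}G(t,s)O(s)$ is positive definite, being a limit of such kernels, and it is continuous by (5.2). Since $g(t,t)=1$, this gives the vectors $\psi_t$.

For $t\ge0$, the limit of (5.2) for this single pair is the integrated form of

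$$
q\,\partial_tG(t,s)=-\int_{-T}^bh(t,u)\big[G-2\cdot1_{u<s}\operatorname{Re}G\big](u,s)\,du+\int_{-T}^b\big[h-2\cdot1_{u<t}\operatorname{Re}h\big](t,u)\,G(u,s)\,du ,
$$

where $b\ge t,s$. The two integrals come from the two branches. This equation is (2.3). Its right side is continuous in $t\ge0$, so $G(\cdot,s)$ is $C^1$ there.

Finally, $\sum_i\mathrm i[H,\chi_i]\chi_i=2\mathrm iqH$. Apply (5.1) to the pair above at $s=t>0$ and let $N\to\infty$. This gives

$$
\mathrm i\epsilon_N\to q\,\partial_tg(t,s)\big|_{s=t}=2\mathrm i\operatorname{Im}\int_{-T}^tg(t,u)^q\,du .
$$

This is (2.4) for $t>0$, and the case $t=0$ follows by continuity. ∎

## References

[BFS] V. Bach, J. Fröhlich, I. M. Sigal, Return to equilibrium, *J. Math. Phys.* 41 (2000), 3985.

[BJS] R. Bhattacharya, D. P. Jatkar, N. Sorokhaibam, Quantum quenches and thermalization in SYK models, *JHEP* 07 (2019), 066.

[BKM] A. Basu, P. K. Kothari, S. Midha, Sharp bounds on ground state energy of the SYK model, arXiv:2607.27185.

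[EKSS] A. Eberlein, V. Kasper, S. Sachdev, J. Steinberg, Quantum quench of the Sachdev–Ye–Kitaev model, *Phys. Rev. B* 96 (2017), 205123.

[GPSZ] D. Gamarnik, F. Pernice, A. Schmidhuber, A. Zlokapa, The free energy limit of the SYK model at high temperature, arXiv:2605.02768.

[He] Y. He, Free energy and spectral edge of the SYK model, arXiv:2607.18998.

[JP] V. Jakšić, C.-A. Pillet, On a model for quantum friction III: Ergodic properties of the spin-boson system, *Commun. Math. Phys.* 178 (1996), 627.

[K] A. Kitaev, A simple model of quantum holography, talks at KITP (2015).

[KM] I. Kourkoulou, J. Maldacena, Pure states in the SYK model and nearly-AdS$_2$ gravity, arXiv:1707.02325.

[L] J. C. Louw, Analytical solutions to the non-equilibrium Green's functions in large-$q$ SYK models, arXiv:2609.16438.

[LK] J. C. Louw, S. Kehrein, Thermalization of many many-body interacting Sachdev–Ye–Kitaev models, *Phys. Rev. B* 105 (2022), 075117.

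[MS] J. Maldacena, D. Stanford, Remarks on the Sachdev–Ye–Kitaev model, *Phys. Rev. D* 94 (2016), 106002.

[OL] A. Osterkorn, J. C. Louw, What does "instant thermalization" in large-$q$ SYK models mean?, arXiv:2609.17794.

[PC] S. Pilatowsky-Cameo, S. Choi, Quantum thermalization must occur in translation-invariant systems at high temperature, arXiv:2409.07516.

[Sp] H. Spohn, Kinetic equations from Hamiltonian dynamics: Markovian limits, *Rev. Mod. Phys.* 52 (1980), 569.

[ST] N. Shiraishi, H. Tasaki, Nature abhors a vacuum: A simple rigorous example of thermalization in an isolated macroscopic quantum system, arXiv:2310.18880.

[SY] S. Sachdev, J. Ye, Gapless spin-fluid ground state in a random quantum Heisenberg magnet, *Phys. Rev. Lett.* 70 (1993), 3339.
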